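# Fourier decay for self-affine and Furstenberg measures without splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Li and Sahlsten that non-trivial self-affine measures have power Fourier decay when their linear parts are strongly irreducible and projectively non-compact. We also prove power Fourier decay of Furstenberg measures and a uniform spectral gap, both for strongly irreducible proximal random matrix products and for Zariski-dense random walks on arbitrary non-compact real semisimple groups. An exponential error term in the renewal theorem follows. Results in this generality were previously known for split groups. The main tool is a flattening theorem for families of possibly nonlinear phases, proved by a martingale argument.

## 1. Introduction

### 1.1. Previous results

A set of matrices is *strongly irreducible* if it preserves no finite union of proper non-zero subspaces. A group or semigroup of matrices is *proximal* if some element has a simple eigenvalue of strictly largest modulus.

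Let $\nu=\sum_j p_j(A_j\cdot+b_j)_*\nu$ be a self-affine measure on $\mathbb R^d$, $d\ge2$. Here the finitely many $A_j$ are invertible contractions and $p_j>0$. Assume that $\nu$ is not a point mass, and let $\Gamma$ be the group generated by the $A_j$. Li and Sahlsten [LS] proved the following.

- If $\Gamma$ is strongly irreducible and proximal, then $\hat\nu(\xi)\to0$ as $\xi\to\infty$.
- If the Zariski closure of $\Gamma$ is connected, reductive, $\mathbb R$-split and irreducible, then $\hat\nu$ has power decay.

For $d=2,3$ they obtained power decay whenever $\Gamma$ is strongly irreducible and projectively non-compact. They conjectured [LS, §1.2] that splitting is unnecessary, and even that proximality is unnecessary. The first missing cases they list are $\mathrm{SO}(1,3)$ and $\mathrm{SL}_2(\mathbb C)$ acting on $\mathbb R^4$. See [FY, §1.1] for a recent account of the subject.

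The splitting hypothesis comes from work of Li [Li]. For Zariski-dense random walks on *split* semisimple groups, he proved power Fourier decay of the Furstenberg measure, a uniform spectral gap, and a renewal theorem with exponential error. He notes that his method does not cover $\mathrm{SL}_2(\mathbb C)$ [Li, Remark 1.8]. Without splitting, Boyer [Bo] obtained a polynomial error in the renewal theorem. Fourier decay is also known for certain measures attached to convex cocompact groups and uniformly contracting conformal systems [BD, LNP, K1, BKS, ARW]. Those results do not cover general random walks.

### 1.2. New results

**Theorem A.** Let $\mu$ be a probability measure on the invertible affine maps $x\mapsto Ax+b$ of $\mathbb R^d$. Assume that $\int(\|A\|+\|A^{-1}\|+\|b\|)^{s_0}d\mu<\infty$ for some $s_0>0$, and that the top Lyapunov exponent of the linear parts is negative. Assume that the stationary measure $\nu$ is not supported on an affine hyperplane.

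1. For every $\varepsilon>0$ there is $\delta>0$ such that, for $T\geq1$, the set $\{\|\xi\|\le T:|\hat\nu(\xi)|\ge T^{-\delta}\}$ is covered by $O_\varepsilon(T^\varepsilon)$ unit balls.
2. If no probability measure on $\mathbb P(\mathbb R^d)$ is invariant under $\mu$-almost every $A^{\mathsf T}$, then $|\hat\nu(\xi)|=O(\|\xi\|^{-\kappa})$ for some $\kappa>0$.

**Corollary A′ (the Li–Sahlsten conjecture).** Let $\nu$ be a self-affine measure that is not a point mass. If $\Gamma$ is strongly irreducible and its image in $\mathrm{PGL}_d(\mathbb R)$ is not relatively compact, then $\nu$ has power Fourier decay. In particular, this holds if $d\geq 2$ and $\Gamma$ is strongly irreducible and proximal.

Non-compactness cannot be dropped. Take $\vartheta=2+i$ and the maps $z/\vartheta$ and $z/\vartheta+1$ on $\mathbb C$, with equal weights. Then $\Gamma$ is strongly irreducible on $\mathbb R^2$, but for all $n\ge0$,
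$$\Big|\int e^{2\pi i\operatorname{Re}(\vartheta^nz)}d\nu\Big|=\prod_{j\ge1}|\cos(\pi\operatorname{Re}\vartheta^{-j})|>0.$$

The remaining results concern two settings. In both, $\mu$ is a probability measure with $\int\max(\|g\|,\|g^{-1}\|)^{s_0}d\mu<\infty$ for some $s_0>0$, and $\nu$ is the unique stationary measure on $X$.

**(P)** $V$ is a Euclidean space of dimension $d\ge2$, and $\operatorname{supp}\mu\subset\mathrm{GL}(V)$ generates a strongly irreducible proximal semigroup. Here $X=\mathbb P(V)$ and $\sigma(g,x)=\log(\|gx\|/\|x\|)$.

**(F)** $G$ is the group of real points of a connected semisimple algebraic group, $G$ is non-compact, and $\operatorname{supp}\mu$ generates a Zariski-dense subgroup. Here $X=G/P$ with $P$ a minimal parabolic subgroup, and $\sigma:G\times X\to\mathfrak a$ is the Iwasawa cocycle.

In (F), let $K$ be the maximal compact subgroup, $o=eP$, and $\alpha_1,\dots,\alpha_r$ the simple restricted roots. For $x=ko$ with $k\in K$, put $H^j_x=k_*(\mathfrak g_{-\alpha_j}\cdot o)\subset T_xX$.

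**Theorem B.**

1. In (P), there are $C,\kappa>0$ such that, for all $\xi,f\in V^*$ with $\|f\|=1$,
$$\Big|\int e^{i\xi(x)/f(x)}d\nu(x)\Big|\le C\|\xi\wedge f\|^{-\kappa}.$$
Thus $\nu$ has power Fourier decay in every affine chart, uniformly in the chart.
2. In (F), let $\varphi\in C^2(X,\mathbb R)$ and let $\psi$ be Hölder continuous. Suppose that $d_x\varphi|_{H^j_x}\neq0$ for all $j$ and all $x\in\operatorname{supp}\nu\cap\operatorname{supp}\psi$. Then $\int e^{it\varphi}\psi\,d\nu=O(|t|^{-\kappa})$ for some $\kappa>0$.

For $\mathrm{SL}_2(\mathbb C)$ and $\mathrm{SO}(n,1)$, the condition in part 2 is simply $d_x\varphi\neq0$.

Define $P_zF(x)=\int e^{z\cdot\sigma(g,x)}F(gx)\,d\mu(g)$, where $z\in\mathbb C$ in (P) and $z\in\mathfrak a^*_{\mathbb C}$ in (F).

**Theorem C.** In (P) and in (F), for every sufficiently small $s>0$ and every $b_0>0$, there are $C,\delta>0$ such that
$$\|P_{a+ib}^n\|_{C^s(X)\to C^s(X)}\le C(1+|b|)^2e^{-\delta n}\qquad(n\ge0,\ |a|\le\delta,\ |b|\ge b_0).$$

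**Corollary D.** In (P), suppose that the top Lyapunov exponent $\lambda_1$ is positive. There is $\delta>0$ such that, for $u\in C_c^4(\mathbb R)$ and $t\ge0$, uniformly in $x$,
$$\sum_{n\ge0}\int u(\sigma(g,x)-t)\,d\mu^{*n}(g)=\frac1{\lambda_1}\int u+O_u(e^{-\delta t}).$$

No separation, discreteness or Diophantine condition is assumed. We do not compute the exponents.

### 1.3. Method

We use the scheme of Khalil [K1], developed further in [BKS].

1. Flattening confines the large Fourier coefficients to a very sparse set.
2. Stationarity writes any one coefficient as an average of others.
3. A separation estimate shows that this average rarely meets the sparse set.

The flattening theorem of [K2] assumes local non-concentration near hyperplanes. This can fail for our measures, which may be nearly one-dimensional at small scales. The same obstacle for self-similar measures on curves was overcome in [AK].

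We therefore prove a different flattening theorem. Its counting step is an Erdős–Kahane argument (see [PSS], and [T] for flattening of self-similar measures). The usual infinite product formula is unavailable, and a submartingale replaces it. The passage from oscillatory integrals to a spectral gap follows the approach of Dolgopyat [D] and Li [Li].

**Notation.** The elements $g_1,g_2,\dots$ are independent with law $\mu$. We put $w_n=g_1\cdots g_n$ and, for a phase $\phi$, $\phi_n=\phi\circ w_n$. The letter $c$ denotes a positive constant that may change from line to line. Implied constants may depend on $\mu$.

If $\nu$ is stationary and $F$ is bounded, then $M_nF=\int F(w_nx)\,d\nu(x)$ is a bounded martingale. Hence, for every almost surely finite stopping time $\tau$,
$$\int F\,d\nu=\mathbf E\int F(w_\tau x)\,d\nu(x).\tag{1}$$

## 2. Flattening for a family of phases

Let a Lie group $G$ act on a manifold $X$, and let $\mu$ be a probability measure on $G$. Suppose there is a measurable map $\pi:G^{\mathbb N}\to X$ with $\pi(g_1,g_2,\dots)=g_1\pi(g_2,g_3,\dots)$ almost surely. Let $\nu$ be the law of $x_\infty=\pi(g_1,g_2,\dots)$. Then $M_nF=\mathbf E[F(x_\infty)\mid g_1,\dots,g_n]$, which converges to $F(x_\infty)$ in $L^2$.

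Fix $p\in(0,1]$. For a real measurable function $\psi$, put
$$\hat\nu(\psi)=\int e^{i\psi}d\nu,\qquad \Delta\psi(x,x')=\psi(x)-\psi(x'),\qquad N(\psi)=\Big(\iint|\Delta\psi|^p\,d\nu\,d\nu\Big)^{1/p}.$$
Diameters of sets of functions are measured by $N(\psi-\psi')$.

Let $\mathcal F$ and $\mathcal D$ be families of real functions, both invariant under composition with $G$. Assume that $0\in\mathcal F$, that $\mathcal F-\mathcal F\subset\mathcal D$, and that $\mathbb R\mathcal D=\mathcal D$. Assume there are $C_0,D\ge1$, $\lambda\in(0,1)$, and a function $\ell:G\to[1,\infty)$ with $\int\ell^{s_1}d\mu<\infty$ for some $s_1>0$, such that the following hold.

- **(H1)** $N(\psi)\le\ell(g)N(\psi\circ g)$ for $\psi\in\mathcal D$ and $g\in\operatorname{supp}\mu$.
- **(H2)** $\mathbf E\,N(\psi_n)^p\le C_0\lambda^nN(\psi)^p$ for $\psi\in\mathcal D$.
- **(H3)** $\iint|\Delta\psi|^{2p}d\nu\,d\nu\le C_0N(\psi)^{2p}<\infty$ for $\psi\in\mathcal D$.
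- **(H4)** For $0<\rho\le1$, the set $\{\psi\in\mathcal D:N(\psi)\le1\}$ is a union of at most $C_0\rho^{-D}$ sets of diameter at most $\rho$.

**Theorem 2.1.** For every $\varepsilon>0$ there is $\delta>0$ such that, for $T\ge1$, the set
$$\{\phi\in\mathcal F:N(\phi)\le T,\ |\hat\nu(\phi)|\ge T^{-\delta}\}$$
is covered by $O_\varepsilon(T^\varepsilon)$ sets of the form $\{\phi:N(\phi-\phi^0)\le1\}$ with $\phi^0\in\mathcal F$.

### 2.1. Resonant phases

Write $D_k=M_k-M_{k-1}$ and fix $\theta\in(\lambda,1)$. Define
$$\Theta(\phi)=\sum_{k\ge1}\theta^k\,\mathbf E|D_ke^{i\phi}|^2,\qquad Z(\phi)=|\hat\nu(\phi)|^2+\Theta(\phi).$$
By orthogonality, $|\hat\nu(\phi)|^2+\sum_k\mathbf E|D_ke^{i\phi}|^2=1$. Hence $0<Z\le1$.

For $\gamma>0$, call $\phi$ *$\gamma$-resonant* if $\Theta(\phi)\le\gamma^2|\hat\nu(\phi)|^2$. In that case $\hat\nu(\phi)\ne0$. Let $B_n(\phi)$ be the number of $k\in\{0,\dots,n-1\}$ for which $\phi_k$ is not $\gamma$-resonant.

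**Lemma 2.2.** There is $\beta=\beta(\gamma)>0$ such that $|\hat\nu(\phi)|^2\le\mathbf E\,e^{-\beta B_n(\phi)}$ for all $\phi$ and $n$.

*Proof.* Conditioning on the first step shifts the martingale differences by one index. Therefore
$$\int Z(\phi\circ g)\,d\mu(g)=|\hat\nu(\phi)|^2+\mathbf E|D_1e^{i\phi}|^2+\sum_{k\ge1}\theta^k\mathbf E|D_{k+1}e^{i\phi}|^2=Z(\phi)+(\theta^{-1}-1)\Theta(\phi).$$
This is always at least $Z(\phi)$. If $\phi$ is not resonant, it is at least $e^\beta Z(\phi)$, where
$$e^\beta=1+(\theta^{-1}-1)\frac{\gamma^2}{1+\gamma^2}.$$
Thus $Z(\phi_n)e^{-\beta B_n(\phi)}$ is a submartingale. The lemma follows from $|\hat\nu|^2\le Z\le1$. ∎

**Lemma 2.3.** There is $\rho_0\in(0,1]$ with the following property. For each $\rho>0$ there is $\gamma>0$ such that any two $\gamma$-resonant $\phi,\phi'\in\mathcal F$ satisfy
$$N(\phi'-\phi)\le\rho_0\ \Longrightarrow\ N(\phi'-\phi)\le\rho.$$

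*Proof.* Put $\rho_0=(8C_0)^{-1/p}$ and $\psi=\phi'-\phi$, and suppose that $0<N(\psi)\le\rho_0$. We use the identity $1-|\hat\nu(\psi)|^2=\iint(1-\cos\Delta\psi)\,d\nu\,d\nu$.

The variable $|\Delta\psi|^p/N(\psi)^p$ has mean $1$ and second moment at most $C_0$. By the Paley–Zygmund and Markov inequalities, it lies in $[1/2,8C_0]$ with probability at least $1/(8C_0)$. On this event $|\Delta\psi|\le1$. Hence, for a constant $c_1>0$,
$$1-|\hat\nu(\psi)|^2\ge c_1N(\psi)^2.\tag{2}$$

Since $1-\cos t\le2|t|^p$, (H2) gives
$$\mathbf E|D_ke^{i\psi}|^2\le\mathbf E\big(1-|\hat\nu(\psi_{k-1})|^2\big)\le2C_0\lambda^{k-1}.$$
As $\theta>\lambda$, it follows that $\sum_k\theta^{-k}\mathbf E|D_ke^{i\psi}|^2\le C_1^2$ for a constant $C_1$.

Orthogonality of martingale differences gives
$$\hat\nu(\phi')=\hat\nu(\phi)\hat\nu(\psi)+\sum_{k\ge1}\mathbf E\big[D_ke^{i\phi}\cdot D_ke^{i\psi}\big].$$
By Cauchy–Schwarz and resonance, $|\hat\nu(\phi')|\le|\hat\nu(\phi)|\,(|\hat\nu(\psi)|+C_1\gamma)$.

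By symmetry we may assume that $0<|\hat\nu(\phi)|\le|\hat\nu(\phi')|$. Then $|\hat\nu(\psi)|\ge1-C_1\gamma$, and (2) gives $c_1N(\psi)^2\le2C_1\gamma$. Take $\gamma=c_1\rho^2/(2C_1)$. ∎

### 2.2. Proof of Theorem 2.1

By (H4), we may assume that $T$ is large. Let $E$ be a finite subset of the set in the theorem, with $N(\phi-\phi')>1$ for distinct $\phi,\phi'\in E$. It suffices to prove $|E|\ll_\varepsilon T^\varepsilon$, since a maximal such set gives the required cover.

**Parameters.** Put $A=(p+1)/\log(1/\lambda)$, $n=\lceil A\log T\rceil$ and $\eta=\varepsilon/(4A)$. By (H2), $\mathbf P(N(\phi_n)>1)\le C_0/T$ for $\phi\in E$.

For $L\ge1$, let $Y(g)=\mathbf 1_{\ell(g)>L}\log(C_0\ell(g)^D)$. Put $s=s_1/D$. By dominated convergence we can fix $L$ with $\int e^{sY}d\mu\le e^{s\eta/2}$. Then
$$\mathbf P\Big(\sum_{k\le n}Y(g_k)>\eta n\Big)\le e^{-s\eta n/2}.$$

Put $\rho=\rho_0/L$. Take $\gamma$ from Lemma 2.3, and then $\beta$ from Lemma 2.2. Choose $\eta'\in(0,1/2)$ with
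$$H(\eta')+\eta'\log(C_0L^D)\le\eta,\qquad\text{where } H(t)=-t\log t-(1-t)\log(1-t).$$
Finally, choose $\delta>0$ with $2\delta<\min(1,\ \varepsilon/2,\ s\eta A/2,\ \beta\eta'A)$.

**Choosing one path.** For $\phi\in E$, Lemma 2.2 gives $T^{-2\delta}\le\mathbf P(B_n(\phi)\le\eta'n)+e^{-\beta\eta'n}$. So, for large $T$, the event
$$B_n(\phi)\le\eta'n,\qquad N(\phi_n)\le1,\qquad\sum_{k\le n}Y(g_k)\le\eta n\tag{3}$$
has probability at least $T^{-2\delta}/2$.

By averaging, there are $g_1,\dots,g_n\in\operatorname{supp}\mu$ for which (3) holds for at least $T^{-2\delta}|E|/2$ elements of $E$. Fix this path. Sort these elements by their set $J\subset\{0,\dots,n-1\}$ of non-resonant times. There are at most $e^{H(\eta')n}$ possible sets $J$. Let $E_J$ be one of the resulting classes.

**Counting backwards.** We construct successively finer partitions $\mathcal P_n,\dots,\mathcal P_0$ of $E_J$, such that $N(\phi_k-\phi_k')\le\rho$ whenever $\phi$ and $\phi'$ lie in the same cell of $\mathcal P_k$. By (3) and (H4), we can choose $\mathcal P_n$ with at most $C_0\rho^{-D}$ cells.

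On a cell of $\mathcal P_{k+1}$, (H1) gives $N(\phi_k-\phi'_k)\le\ell(g_{k+1})\rho$. There are two cases.

- If $k\notin J$ and $\ell(g_{k+1})\le L$, this bound is at most $\rho_0$. Lemma 2.3 improves it to $\rho$, so we keep the cell.
- Otherwise, subtract one fixed element of the cell and rescale. By (H4), the cell splits into at most $C_0\ell(g_{k+1})^D$ cells with the required property.

The cells of $\mathcal P_0$ are singletons, because $\rho\le1$. Therefore
$$|E_J|\le C_0\rho^{-D}(C_0L^D)^{\eta'n}e^{\eta n}.$$
Summing over $J$ gives $|E|\ll_\varepsilon T^{2\delta}e^{2\eta n}\ll_\varepsilon T^\varepsilon$. ∎

### 2.3. From separation to decay

Fix $c_0>0$ with $(\int\ell^{s_1}d\mu)^{c_0}\le e^{s_1/8}$, and put $m=\lfloor c_0\log T\rfloor$. Markov's inequality gives
$$\mathbf P\big(\ell(g_1)\cdots\ell(g_m)\ge T^{1/4}\big)\le T^{-s_1/8}.\tag{4}$$

**Proposition 2.4.** Suppose there is $c_2>0$ such that, for all $\phi,\phi^0\in\mathcal F$ with $T=N(\phi)$ large,
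$$\mathbf P\big(N(\phi_m)\ge T^{1/2},\ N(\phi_m-\phi^0)\le1\big)\ll T^{-c_2}.\tag{5}$$
Then $|\hat\nu(\phi)|\ll N(\phi)^{-\kappa}$ on $\mathcal F$ for some $\kappa>0$.

*Proof.* By (H1), (4) and (H2), we have $T^{1/2}\le N(\phi_m)\le T^2$ outside an event of probability $O(T^{-c})$. Apply Theorem 2.1 at scale $T^2$ with $\varepsilon=c_2/4$. Then (1) and (5) give
$$|\hat\nu(\phi)|\le\mathbf E|\hat\nu(\phi_m)|\ll T^{-c}+T^{-2\delta}+T^{c_2/2}T^{-c_2}.\qquad∎$$

## 3. Self-affine measures

We use the following result of Gorodetski, Kleptsyn and Monakov [GKM, Theorem 2.6 and Remark 2.7].

> Consider independent identically distributed diffeomorphisms of a closed manifold whose bi-Lipschitz constants have a finite positive moment. Suppose that no probability measure is invariant under almost all of them. Then the image of any point after $m$ steps lies in any given ball of radius $t$ with probability $O(t^c+e^{-cm})$, uniformly in the point and the ball.

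**Proof of Theorem A.** Write $g_kx=A_kx+b_k$. Choose $n_0$ with $\mathbf E\log\|A_1\cdots A_{n_0}\|<0$. For small $s\in(0,1]$ we then have $\mathbf E\|A_1\cdots A_{n_0}\|^s<1$. By submultiplicativity, $\mathbf E\|A_1\cdots A_n\|^s\ll e^{-cn}$. Hence
$$x_\infty=\sum_{n\ge1}A_1\cdots A_{n-1}b_n$$
converges almost surely, has law $\nu$, and has a finite $s$-th moment.

Take $p=s/2$, and let $\mathcal F=\mathcal D$ consist of the affine functions $\psi(x)=\langle\xi,x\rangle+t$. Since $\nu$ is not supported on a hyperplane, $N(\psi)>0$ when $\xi\ne0$. Compactness of the unit sphere gives
$$N(\psi)\asymp\|\Delta\psi\|_{L^{2p}}\asymp\|\xi\|.$$
Composition with $g$ replaces $\xi$ by $A^{\mathsf T}\xi$. So (H1)–(H4) hold with $\ell(g)=C\max(1,\|A^{-1}\|)$, and Theorem 2.1 proves part 1.

For part 2, let $\xi$ and $\xi^0$ be the frequencies of $\phi$ and $\phi^0$. On the event in (5), the vector $A_m^{\mathsf T}\cdots A_1^{\mathsf T}\xi$ has norm $\gg T^{1/2}$ and lies within $O(1)$ of $\xi^0$. Its direction therefore lies in a fixed ball of radius $O(T^{-1/2})$ in $\mathbb P(\mathbb R^d)$. The quoted theorem gives (5), and Proposition 2.4 applies. ∎

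**Proof of Corollary A′.** The direction of the affine span of $\operatorname{supp}\nu$ is a non-zero $\Gamma$-invariant subspace, so it is $\mathbb R^d$. The group $\Gamma^{\mathsf T}$ is strongly irreducible and is not relatively compact in $\mathrm{PGL}_d(\mathbb R)$. By Furstenberg's lemma [Fu], such a group preserves no probability measure on projective space. Apply Theorem A(2). ∎

## 4. Furstenberg measures on projective space

We work in (P). Points of $\mathbb P(V)$ are represented by unit vectors, and $d(x,x')=\|x\wedge x'\|$. We use three classical facts; see [BL, Part A, Chapters III, V, VI] and [BQ, Theorem 14.1].

- **(F1)** (Furstenberg) Almost surely, $(w_n)_*\nu$ converges to a point mass $\delta_{x_\infty}$. This provides the map $\pi$ of Section 2.
- **(F2)** (Le Page) For small $s>0$, $\mathbf E\,d(w_nx,w_nx')^s\ll e^{-cn}d(x,x')^s$.
- **(F3)** (Guivarc'h) For small $s>0$, $\sup_{\|f\|=1}\int|f(x)|^{-s}d\nu(x)<\infty$.

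In particular, hyperplanes are null for every $g_*\nu$. We may therefore use functions defined off finitely many hyperplanes.

These facts also hold for the transposed walk on $V^*$, with stationary measure $\nu^*$. They imply that, for unit $f\in V^*$ and unit $v\in V$,
$$\mathbf P\big(|(w_m^{\mathsf T}f)(v)|\le t\|w_m^{\mathsf T}f\|\big)\ll t^c+e^{-cm}.\tag{6}$$
Indeed, take $y$ with law $\nu^*$, independent of $w_m$. By (F2) and Markov's inequality, $d(w_m^{\mathsf T}f,w_m^{\mathsf T}y)\le e^{-cm}$ outside an event of probability $O(e^{-cm})$. Now apply (F3) to $w_m^{\mathsf T}y$, which has law $\nu^*$.

Let
$$\mathcal F=\{\xi/f\},\qquad\mathcal D=\{q/(ff')\},$$
where $\xi\in V^*$, $f,f'\in V^*\setminus\{0\}$, and $q$ is a quadratic form. Choose $p$ so small that (F2) and (F3) hold for all $s\le8p$.

**Lemma 4.1.** These families satisfy (H1)–(H4). Moreover, $N(\xi/f)\asymp\|\xi\wedge f\|$ when $\|f\|=1$.

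*Proof.* Put $\Lambda=\operatorname{supp}\nu$ and $W=\operatorname{span}\{x\otimes x:x\in\Lambda\}$. Write $\psi=q/Q$, where $Q=ff'$ with $f,f'$ unit. On $\Lambda\times\Lambda$,
$$\Delta\psi(x,x')=\frac{q(x)Q(x')-q(x')Q(x)}{Q(x)Q(x')}=\frac{\Omega(x\otimes x,\,x'\otimes x')}{Q(x)Q(x')},\tag{7}$$
where $\Omega$ is an alternating bilinear form on $W$.

*(H3).* If a form $\Omega$ on $W$ is non-zero, the last numerator in (7) is not identically zero on $\Lambda\times\Lambda$. By compactness of the unit sphere of such forms, its $L^p$ quasi-norm is $\gg\|\Omega\|$. Using $|Q|\le1$ for the lower bound and (F3) for the upper bound, we obtain
$$\|\Omega\|\ll N(\psi)\le\|\Delta\psi\|_{L^{2p}}\ll\|\Omega\|.$$
Since $\Lambda$ spans $V$, the same argument applies to $\Delta(\xi/f)=(\xi\wedge f)(x,x')/(f(x)f(x'))$. This proves the last assertion of the lemma.

*(H1).* For $g\in\operatorname{supp}\mu$ we have $g\Lambda\subset\Lambda$, so $(g\otimes g)W=W$. The form attached to $\psi\circ g$ is the pullback of $\Omega$ by $g\otimes g$, divided by $\|g^{\mathsf T}f\|^2\|g^{\mathsf T}f'\|^2$. So we can take $\ell(g)=C(\|g\|\|g^{-1}\|)^4$.

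*(H2).* Let $x,x'$ have law $\nu$, independently of each other and of $w_n$. Put $y=w_nx$ and $y'=w_nx'$; each has law $\nu$. Since $\Omega$ is alternating, $|\Omega(y\otimes y,y'\otimes y')|\ll\|\Omega\|\,d(y,y')$. By Cauchy–Schwarz, (F2) and (F3),
$$\mathbf E\,N(\psi_n)^p\ll\|\Omega\|^p\big(\mathbf E\,d(y,y')^{2p}\big)^{1/2}\Big(\int|Q|^{-4p}d\nu\Big)^{1/2}\ll e^{-cn}N(\psi)^p.$$

*(H4).* If $N(\psi)\le1$, the triple $(\Omega,f,f')$ lies in a fixed bounded subset of a finite-dimensional space. If two such triples are within distance $\rho$, then (7) gives
$$|\Delta\psi-\Delta\tilde\psi|\ll\rho\,|Q(x)Q(x')\tilde Q(x)\tilde Q(x')|^{-1}.$$
By (F3), $N(\psi-\tilde\psi)\ll\rho$. Covering the set of triples by small cubes proves (H4). ∎

The next lemma provides separation. It says that large phases which are close to one another must have nearly dependent denominators.

**Lemma 4.2.** Let $\phi^0\in\mathcal F$. For $1\le i\le d$, let $\phi^i=\xi_i/f_i$ with $\|f_i\|=1$ and $N(\phi^i-\phi^0)\le1$. Then
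$$N(\phi^1)\,|\det(f_1,\dots,f_d)|\ll1.$$

*Proof.* We may assume that the determinant is non-zero. Put $R=|\det(f_1,\dots,f_d)|^{-1}$.

Adding a constant to $\phi^i$ changes neither $f_i$ nor any value of $N$. By Fubini's theorem, we may therefore assume that $\int|\phi^i-\phi^0|^pd\nu\le1$ for each $i$. There is then a set $S$ with $\nu(S)\ge1/2$ on which $|\phi^i-\phi^0|\le(2d)^{1/p}$ for all $i$.

Define $U\in\operatorname{End}(V)$ by $f_i\circ U=\xi_i$. For $x\in S$ we have $|f_i(Ux-\phi^0(x)x)|\ll1$ for all $i$. By Cramer's rule,
$$Ux=\phi^0(x)x+O(R)\qquad(x\in S).\tag{8}$$

By (F3), there is a constant $t_0>0$ such that the $t_0$-neighbourhoods of any $d$ hyperplanes have total mass less than $1/2$. Choose $x_1,\dots,x_d\in S$, each at distance at least $t_0$ from the span of its predecessors. Then choose $x_0\in S$ at distance at least $t_0$ from each hyperplane spanned by $d-1$ of them. The basis $(x_j)$ has determinant $\gg1$ in absolute value, and $x_0=\sum_j a_jx_j$ with $|a_j|\asymp1$.

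Put $t=\phi^0(x_0)$. Applying (8) to $x_0,\dots,x_d$ gives
$$\sum_ja_j(\phi^0(x_j)-t)x_j=O(R).$$
Thus $\phi^0(x_j)=t+O(R)$ for each $j$. By (8) again, $\|U-tI\|\ll R$. Hence $N(\phi^1)\ll\|\xi_1-tf_1\|\ll R$. ∎

**Proof of Theorem B(1).** Let $\phi=\xi/f$, and let $u$ be the probability in (5). Take independent copies $h_1,\dots,h_d$ of $w_m$, and put $f_i=h_i^{\mathsf T}f/\|h_i^{\mathsf T}f\|$. Applying Lemma 4.2 to the phases $\phi\circ h_i$ gives
$$u^d\le\mathbf P\big(|\det(f_1,\dots,f_d)|\le CT^{-1/2}\big).$$
On the last event, some $f_i$ is within $O(T^{-1/(2d)})$ of the span of its predecessors. Condition on the predecessors, and apply (6) to a unit vector that they all annihilate. This gives $u^d\ll T^{-c}$. So (5) holds, and Proposition 2.4 and Lemma 4.1 finish the proof. ∎

## 5. Flag varieties and nonlinear phases

In (F), we use the following standard structure theory [BQ, Chapters 6 and 10]. There are irreducible proximal representations $V_1,\dots,V_r$ of $G$ with these properties.

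- Their highest restricted weights $\chi_j$ form a basis of $\mathfrak a^*$. The other weights of $V_j$ are $\chi_j-\alpha_j$ and weights obtained from it by subtracting further simple roots.
- Each $V_j$ has a $K$-invariant Euclidean norm for which the weight spaces are orthogonal. Let $v_j$ be a unit highest weight vector.
- The map $x=go\mapsto(x_j)_j=(\mathbb Rgv_j)_j$ is a smooth embedding of $X$ in $\prod_j\mathbb P(V_j)$.
- We have $\chi_j(\sigma(g,x))=\log(\|gx_j\|/\|x_j\|)$.

Moreover, a Zariski-dense subsemigroup of $G$ is strongly irreducible and proximal in every irreducible proximal representation.

In (P), put $r=1$ and $V_1=V$. In both settings, give $X$ the metric $\max_jd(x_j,x_j')$, and identify $\sigma(g,x)$ with $(\log(\|gx_j\|/\|x_j\|))_j\in\mathbb R^r$. We use the maximum norm on $\mathbb R^r$. Facts (F2), (F3) and (6) hold in each factor. From now on,
$$\ell(g)=\max_j\big(\|g\|_{V_j}\|g^{-1}\|_{V_j}\big)^2.$$
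This bounds the bi-Lipschitz constants of $g$ on each $\mathbb P(V_j)$ and of $g^{\mathsf T}$ on each $\mathbb P(V_j^*)$.

**Lemma 5.1.** There is $\kappa>0$ such that, for $\xi_j,f_j\in V_j^*$ with $\|f_j\|=1$, the phase $\phi(x)=\sum_j\xi_j(x_j)/f_j(x_j)$ satisfies
$$|\hat\nu(\phi)|\ll\big(\max_j\|\xi_j\wedge f_j\|\big)^{-\kappa}.$$

*Proof.* In (P), this is Theorem B(1). Consider (F).

The highest weight of $\bigotimes_jV_j$ has multiplicity one. By complete reducibility, $v_1\otimes\dots\otimes v_r$ generates an irreducible proximal subrepresentation $V$. The map $x\mapsto x_1\otimes\dots\otimes x_r$ sends $\nu$ to the stationary measure on $\mathbb P(V)$. Over the common denominator $f=f_1\otimes\dots\otimes f_r$, the phase $\phi$ is a ratio $\xi/f$ of linear forms on $V$. By Section 4, $|\hat\nu(\phi)|\ll N(\phi)^{-\kappa}$.

It remains to show that $N(\phi)\gg\max_j\|\xi_j\wedge f_j\|$. After subtracting constants and scaling, we may assume that $\xi_j\perp f_j$ and $\max_j\|\xi_j\|=1$. These parameters form a compact set, on which $N$ is lower semicontinuous by Fatou's lemma. It is therefore enough to exclude $N(\phi)=0$.

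Suppose that $\phi=t$ almost everywhere. Hyperplanes in $\mathbb P(V)$ are null, so $\xi=tf$ on $V$. Hence the rational functions $u_j(g)=\xi_j(gv_j)/f_j(gv_j)$ on $G$ satisfy $\sum_ju_j=t$.

The function $u_j$ is annihilated by the left-invariant vector fields from $\operatorname{Lie}P$ and from $\mathfrak g_{-\alpha_i}$ for $i\ne j$, because these preserve the line $\mathbb Rv_j$. Since $u_j=t-\sum_{i\ne j}u_i$, it is also annihilated by $\mathfrak g_{-\alpha_j}$. Together these subspaces generate $\mathfrak g$, so $u_j$ is constant. By irreducibility, $\xi_j\in\mathbb Rf_j$ for every $j$. This contradicts the normalization. ∎

**Lemma 5.2.** Let $T\ge2$. Let $S_n\ge0$ be functions of $g_1,\dots,g_n$ such that $S_n\ge S_{n-1}/\ell(g_n)$ and $\mathbf ES_n^s\ll T^se^{-cn}$ for a fixed $s>0$. Let $1\le R<S_0$, and let $\tau$ be the first $n$ with $S_n\le R$. Then $\tau<\infty$ almost surely, and for $L\ge1$,
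$$\mathbf P(S_\tau<R/L)\ll L^{-c}\log T.$$

*Proof.* We have $\mathbf P(\tau>n)\ll T^se^{-cn}$, so $\mathbf E\tau\ll\log T$. If $S_\tau<R/L$, then $\ell(g_\tau)>L$. This has probability at most $\sum_{n\ge1}\mathbf P(\tau\ge n)\,\mu(\ell>L)\ll L^{-c}\,\mathbf E\tau$. ∎

**Proof of Theorem B(2).** By complex conjugation, we may assume that $t$ is large and positive. For a Cartan decomposition $g=ke^Hk'$, put
$$\epsilon(g)=\max_je^{-\alpha_j(H)}=\max_j\frac{\|\wedge^2g\|_{\wedge^2V_j}}{\|g\|_{V_j}^2}.$$
The $j$-th ratio is $\ll\max_{a,b}d(ge_a,ge_b)$, where $(e_a)$ is an orthonormal basis of $V_j$. So (F2) gives $\mathbf E\,\epsilon(w_n)^s\ll e^{-cn}$.

Apply Lemma 5.2 with $S_n=t\epsilon(w_n)$, $T=t$, $R=t^{1/3}$ and $L=t^{1/6}$. By (1), it suffices to prove
$$\int e^{it\varphi(gx)}\psi(gx)\,d\nu(x)=O(t^{-c})$$
for products $g$ of elements of $\operatorname{supp}\mu$ with $t^{-5/6}\le\epsilon(g)\le t^{-2/3}$.

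Extend $\varphi$ to a $C^2$ function on $\prod_j\mathbb P(V_j)$. Around $ko$, use the chart $(u_j)\mapsto(\mathbb Rk(v_j+u_j))_j$, where $u_j\perp v_j$. Let $\operatorname{pr}_j$ be the projection to the weight space of $\chi_j-\alpha_j$. Let $l_j$ be the derivative of $\varphi$ at the origin of the chart, restricted to this weight space.

Write $k'x_j=\mathbb R(v_j+u_j(x))$. Then $u_j(x)$ is a linear function of $x_j$ divided by the unit linear form $f_j(x_j)=\langle k'x_j,v_j\rangle$. By (F3), we have $\|u_j(x)\|\le t^{1/12}$ for all $j$, outside a set of measure $O(t^{-c})$.

For the remaining $x$, the description of the weights shows that $gx$ has coordinates
$$e^{-\alpha_j(H)}\operatorname{pr}_ju_j(x)+O(\epsilon(g)^2t^{1/12}).$$
Hence $d(gx,ko)\ll t^{-1/2}$ and $\psi(gx)=\psi(ko)+O(t^{-c})$. Taylor's formula gives
$$t\varphi(gx)=t\varphi(ko)+\sum_jte^{-\alpha_j(H)}\,l_j(\operatorname{pr}_ju_j(x))+O(t^{-1/6}).$$

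If $\psi(ko)=0$, we are done. Otherwise $ko\in\operatorname{supp}\psi$. Also $ko$ is within $O(t^{-1/2})$ of $\operatorname{supp}\nu$, because $g$ maps $\operatorname{supp}\nu$ into itself. The space $H^j_{ko}$ corresponds in our chart to a subspace of the domain of $l_j$. So the hypothesis and compactness give $\|l_j\|\gg1$ for all $j$, when $t$ is large.

The last sum is therefore of the form $\sum_j\xi_j/f_j$, with $\xi_j\perp f_j$ and $\max_j\|\xi_j\|\gg t\epsilon(g)\ge t^{1/6}$. Lemma 5.1 completes the proof. ∎

For Theorem C we need logarithmic phases. For $b\in\mathbb R^r$ and tuples $y,y'$ of non-zero covectors, put
$$I_b(y,y')=\Big|\int\prod_j\Big|\frac{y_j(x_j)}{y'_j(x_j)}\Big|^{ib_j}d\nu(x)\Big|.$$
This depends only on the lines spanned by the covectors.

**Lemma 5.3.** If $\max_j|b_j|\,d(y_j,y'_j)\ge|b|^{1/2}$, then $I_b(y,y')\ll|b|^{-c}$.

*Proof.* We may assume that $T=|b|$ is large. Put
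$$S_n=\max_j|b_j|\,d(w_n^{\mathsf T}y_j,w_n^{\mathsf T}y'_j),\qquad d_n=\max_jd(w_n^{\mathsf T}y_j,w_n^{\mathsf T}y'_j).$$
Choose $m\asymp\log T$ as in (4), for the present function $\ell$. By (F2), $\mathbf E\sup_{n\ge m}d_n^s\ll e^{-cm}$. So there is a constant $\eta\in(0,1/4]$ such that $\sup_{n\ge m}d_n\le T^{-2\eta}$ outside an event of probability $O(T^{-c})$.

Let $\tau$ be the first $n$ with $S_n\le T^\eta$. Since $S_0\ge T^{1/2}$, (4) gives $\mathbf P(\tau\le m)\ll T^{-c}$. Together with Lemma 5.2, this shows that, outside an event of probability $O(T^{-c})$,
$$T^{\eta/2}\le S_\tau\le T^\eta,\qquad d_\tau\le T^{-2\eta}.\tag{9}$$

By (1), $I_b(y,y')\le\mathbf E\,I_b(w_\tau^{\mathsf T}y,w_\tau^{\mathsf T}y')$. Fix an outcome satisfying (9). Represent the new lines by unit covectors $f_j,f_j'$ with $\|f_j-f'_j\|\le\sqrt2\,d(f_j,f_j')$, and put $u_j=(f_j-f_j')/f_j'$.

By (F3), outside a set of measure $O(T^{-c})$ we have $|f_j'(x_j)|\ge T^{-\eta/4}$ for all $j$. At such points $|u_j|\le1/2$, and
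$$|b_j|\,|\log(1+u_j)-u_j|\le|b_j|u_j^2\le2S_\tau d_\tau T^{\eta/2}\le2T^{-\eta/2}.$$
We may therefore replace the phase by $\sum_jb_j(f_j-f_j')/f_j'$, at a cost of $O(T^{-c})$. Lemma 5.1 bounds the resulting integral by $O(S_\tau^{-\kappa})=O(T^{-\kappa\eta/2})$. ∎

## 6. Spectral gap and renewal

**Proof of Theorem C.** Fix $s\le1/4$ so small that (F2) and (F3) hold with exponent $2s$ and $\int\ell^{2s}d\mu<\infty$. Let $[F]$ denote the $s$-Hölder seminorm. For a given $b$, put
$$\langle b\rangle=(1+|b|)^s,\qquad|F|_0=\|F\|_\infty,\qquad|F|_1=[F]/\langle b\rangle.$$

**Step 1: a Lasota–Yorke inequality.** We have $|\sigma(g,x)-\sigma(g,x')|\ll\ell(g)d(x,x')$. Summing along the cocycle and using independence and (F2), we get
$$\mathbf E|\sigma(w_n,x)-\sigma(w_n,x')|^s\ll d(x,x')^s,$$
uniformly in $n$. Since $|e^{iu}-e^{iv}|\le2|u-v|^s$, it follows that
$$|P_{ib}^nF|_0\le|F|_0,\qquad|P_{ib}^nF|_1\ll|F|_0+e^{-cn}|F|_1.\tag{10}$$

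**Step 2: cancellation.** Fix unit covectors $f=(f_j)$. Let $h,h'$ be independent copies of $w_n$, and put $J_n(b)=\mathbf E\,I_b(h^{\mathsf T}f,h'^{\mathsf T}f)$. Choose $j$ with $|b_j|=|b|$. Conditioning on $h'$ and using (6), we have
$$\mathbf P\big(d(h^{\mathsf T}f_j,h'^{\mathsf T}f_j)<|b|^{-1/2}\big)\ll|b|^{-c}+e^{-cn}.$$
Hence Lemma 5.3 gives
$$J_n(b)\ll|b|^{-c}+e^{-cn}.\tag{11}$$

Using unit representatives, define $\tilde F(x)=F(x)\prod_j|f_j(x_j)|^{-ib_j}$. Then
$$e^{ib\cdot\sigma(h,x)}F(hx)=\tilde F(hx)\prod_j|(h^{\mathsf T}f_j)(x_j)|^{ib_j}.\tag{12}$$
Also,
$$|\tilde F(y)-\tilde F(y')|\ll\langle b\rangle(|F|_0+|F|_1)\,d(y,y')^s\sum_j\big(|f_j(y_j)|^{-s}+|f_j(y_j')|^{-s}\big).$$
Take $y=hx$ and $y'=hx'$, where $x,x'$ are independent with law $\nu$. By Cauchy–Schwarz, (F2) and (F3), the mean of the right side is $O(\mathcal E)$, where
$$\mathcal E=\langle b\rangle e^{-cn}(|F|_0+|F|_1).$$

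So in (12) we may replace $\tilde F(hx)$ by $\int\tilde F(hx')\,d\nu(x')$, with mean error $O(\mathcal E)$. This quantity depends only on $h$ and has modulus at most $|F|_0$. Average over $h$, apply Cauchy–Schwarz in $x$, and expand the square. The result is
$$\int|P_{ib}^nF|\,d\nu\le J_n(b)^{1/2}|F|_0+O(\mathcal E).$$

By (F2) and stationarity, for every $x$,
$$|P_{ib}^{2n}F(x)|\le\mathbf E|P_{ib}^nF(w_nx)|\le\int|P_{ib}^nF|\,d\nu+O(e^{-cn}[P_{ib}^nF]).$$
Together with (10), this gives constants $C_2,c_3>0$ such that
$$|P_{ib}^{2n}F|_0\le J_n(b)^{1/2}|F|_0+C_2\langle b\rangle e^{-c_3n}(|F|_0+|F|_1),$$
$$|P_{ib}^{2n}F|_1\le C_2|F|_0+C_2e^{-c_3n}|F|_1.$$
Suppose that $0<q\le1$ and $C_2\langle b\rangle e^{-c_3n}\le q^2$. Then, for the norm $|F|_0+q|F|_1$,
$$\|P_{ib}^{2n}\|\le J_n(b)^{1/2}+(C_2+2)q.\tag{13}$$

**Step 3: imaginary parameters.** Take $q=1/|b|$ and $n=\lceil A\log|b|\rceil$, with $A$ a large constant. By (11), there are $b_1\geq 2$ and $c_4\in(0,1/2]$ such that the right side of (13) is at most $|b|^{-c_4}$ for $|b|\ge b_1$.

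The norm in (13) is equivalent to the $C^s$ norm within a factor $\langle b\rangle/q$. By (10), every power of $P_{ib}$ has $C^s$ norm $O(\langle b\rangle)$. Splitting an arbitrary power into blocks of length $2n$ gives
$$\|P_{ib}^k\|_{C^s}\ll(1+|b|)^2e^{-ck}\qquad(k\ge0).\tag{14}$$

Now let $b_0/2\le|b|\le b_1$. By (11), there is a fixed integer $L$ such that $J_n(Lb)\le1/2$ for all these $b$ and all large $n$. Every real random variable $U$ satisfies
$$1-|\mathbf Ee^{iLU}|\le L^2(1-|\mathbf Ee^{iU}|).$$
To see this, translate $U$ so that $\mathbf Ee^{iU}\ge0$, and use $1-\cos Lt\le L^2(1-\cos t)$. It follows that $J_n(b)\le1-1/(2L^2)$.

Choose a small fixed $q$, and then a large fixed $n$. The right side of (13) is then uniformly less than $1$. So (14) holds for all $|b|\ge b_0/2$, with constants depending on $b_0$.

**Step 4: small real parts.** By the moment assumption, $z\mapsto P_z$ is a holomorphic family of operators on $C^s(X)$ in a strip $|\operatorname{Re}z|<2a_0$. In this strip, $P_z$ is uniformly bounded for the norm $\|F\|_\infty+[F]/(1+|z|)^s$. This follows from
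$$|e^u-e^v|\le2\max(|e^u|,|e^v|)\,|u-v|^s$$
and the Lipschitz bounds for $g$ and $\sigma(g,\cdot)$. Hence $\|P_z^k\|_{C^s}\le(1+|z|)^sC_3^k$ for some $C_3\geq1$. We may assume that $a_0\le b_0/2$.

Fix $|b|\ge b_0$ and a unit vector $v\in\mathbb R^r$. The function
$$\zeta\mapsto\log\big((1+|b|)^{-2}\|P^k_{ib+\zeta v}\|_{C^s}\big)$$
is subharmonic on the half-disc $\{|\zeta|\le a_0,\ \operatorname{Re}\zeta\ge0\}$. It is at most $O(1)-ck$ on the diameter, by (14). It is at most $O(1)+k\log C_3$ on the arc.

The harmonic measure of the arc, seen from a real point $\zeta>0$, tends to $0$ as $\zeta\to0$. So the function is at most $O(1)-ck/2$ for $0\le\zeta\le\delta$, where $\delta>0$ is independent of $b$, $v$ and $k$. This proves Theorem C. ∎

**Proof of Corollary D.** We use Le Page's perturbation theorem [BL, Part A, Chapter V]. For $z$ near $0$,
$$P_z^n=k(z)^n\Pi_z+Q_z^n\qquad(n\geq1),$$
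where all terms are holomorphic in $z$, $k(z)=1+\lambda_1z+O(z^2)$, $\Pi_01=1$, and the spectral radius of $Q_z$ is uniformly less than $1$.

Combine this with Theorem C for a small $b_0$. For some $\delta>0$, the function $\mathcal R(z)=(I-P_z)^{-1}1(x)$ is meromorphic on $|\operatorname{Re}z|\le\delta$. Its only pole there is a simple pole at $0$, with residue $-1/\lambda_1$. Away from this pole it is $O((1+|z|)^2)$, uniformly in $x$.

On the line $\operatorname{Re}z=-\delta$ we have $|P_z^n1|\le P_{-\delta}^n1$. This decays exponentially in $n$, because $0<k(-\delta)<1$.

Let $\tilde u(z)=\int u(y)e^{-zy}dy$, which is $O_u((1+|z|)^{-4})$ in the strip. By Fourier inversion, the renewal sum equals
$$\frac1{2\pi i}\int_{\operatorname{Re}z=-\delta}\tilde u(z)e^{-zt}\mathcal R(z)\,dz.$$
Move the contour to $\operatorname{Re}z=\delta$. The pole contributes $\tilde u(0)/\lambda_1$, and the new integral is $O_u(e^{-\delta t})$. ∎
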